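\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Typical outcomes of prime number races with many contestants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ reduced residues modulo $q$ be ranked by the number of primes up to $x$ that they contain. Assuming the generalized Riemann hypothesis and linear independence, we locate the transition at which a typical outcome of the first $k$ places ceases to have its fair logarithmic density. For prime $q$, the first $k$ places of the race among all residues are asymptotically a uniform random sample if $k=o(\sqrt q)$, and are asymptotically singular to such a sample if $k/\sqrt q\to\infty$. For complete rankings, the transition occurs at $n\asymp(\log q)^2$ for the worst sets of contestants and at $n\asymp\sqrt q\log q$ for almost all sets. Inside the critical window, the densities of complete rankings obey a log-normal law.
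\end{abstract}

\maketitle

\section{Introduction}

The Shanks--R\'enyi problem asks how often the counting functions $\pi(x;q,a)$ of primes in arithmetic progressions stand in a prescribed order. Let $A$ be a set of $n\ge2$ reduced residues modulo $q$, and let $\ba=(a_1,\dots,a_k)$ be a tuple of distinct elements of $A$, which we call an \emph{outcome}. We write $\delta_A(\ba)$ for the logarithmic density of the set of $x$ such that
\[
\pi(x;q,a_1)>\cdots>\pi(x;q,a_k)>\pi(x;q,a)\quad\text{for all other }a\in A.
\]
These densities exist and sum to $1$, by the work of Rubinstein and Sarnak \cite{RS}, under two hypotheses that we assume throughout:
\begin{itemize}
\item GRH: the nontrivial zeros of Dirichlet $L$-functions have real part $\frac12$;
\item LI: the nonnegative ordinates of these zeros, taken over all characters modulo $q$, are linearly independent over $\mathbb Q$.
\end{itemize}

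For fixed $n$, each density tends to its \emph{fair value} $(n-k)!/n!$ as $q\to\infty$. Feuerverger and Martin \cite{FeM} asked how far this persists when $n$ grows with $q$. For complete rankings ($k=n$), every density is asymptotic to the fair value when $n=o(\sqrt{\log q})$, by Lamzouri \cite{L1}, and even when $n=o(\log q/(\log\log q)^4)$, by Harper and Lamzouri \cite{HL}. The latter paper also treats the leader ($k=1$) for $n\le\phi(q)^{1/32}$, and the first $k$ places for $k$ somewhat smaller than $\log q/\log n$. In the other direction, Ford, Harper, and Lamzouri \cite{FHL} constructed extremely biased rankings as soon as $n/\log q\to\infty$.

Those rankings are specially designed, and their existence leaves open the question of when a \emph{typical} outcome stops being fair. This is the form of the problem that we address. The answer turns out to lie far beyond the ranges above, and to state it we need two definitions.

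\begin{definition}
The total variation distance between the first $k$ places and a uniformly chosen outcome is
\[
\Delta_k(A)=\frac12\sum_{\ba}\bigg|\delta_A(\ba)-\frac{(n-k)!}{n!}\bigg|.
\]
\end{definition}

Thus $\Delta_k(A)\to0$ exactly when all but a vanishing proportion of outcomes have density asymptotic to the fair value. Likewise, $\Delta_k(A)\to1$ exactly when a vanishing proportion of outcomes carries density $1-o(1)$.

\begin{definition}\label{r def}
For a character $\chi$ modulo $q$, induced by the primitive character $\chi^*$ of conductor $q^*$, let $v(\chi)=\sum_\gamma(\frac14+\gamma^2)^{-1}$, summed over the ordinates of all nontrivial zeros of $L(s,\chi^*)$. With sums over all characters modulo $q$, including the principal one, put
\[
V=\sum_\chi v(\chi),\qquad r(g)=\frac1V\sum_\chi v(\chi)\chi(g),\qquad
\rho(A)^2=\sum_{\substack{a,b\in A\\a\ne b}}r(ab^{-1})^2,
\]
and
\[
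\eta_k(A)=\frac kn\log\Big(\frac{en}k\Big)\rho(A),\qquad D(q)=1+\sum_{p\mid q}\frac{(\log p)^2}p.
\]
\end{definition}

Note that $1\le D(q)\ll(\log\log q)^2$ for large $q$, and that $D(q)\ll1$ for prime $q$. In the following statements $q\to\infty$, and $A$, $n$, and $k$ may depend on $q$ arbitrarily.

\begin{theorem}\label{main}
Assume GRH and LI. Suppose that
\begin{equation}\label{range}
k\le\sqrt n(\log q)^3,\qquad\text{or that $q$ is prime and }k\le q^{4/7}.
\end{equation}
If $\eta_k(A)\to0$, then $\Delta_k(A)\to0$. If $\eta_k(A)\to\infty$, then $\Delta_k(A)\to1$.
\end{theorem}

The theorem places no upper bound on $n$, and so it applies to the race among all reduced residues.

\begin{corollary}\label{full}
Assume GRH and LI, and let $A$ consist of all reduced residues modulo $q$. Then $\Delta_k(A)\to0$ if $k=o\big(\sqrt{\phi(q)/D(q)}\big)$, while $\Delta_k(A)\to1$ if $k/\sqrt{\phi(q)/D(q)}\to\infty$.
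\end{corollary}

\begin{corollary}\label{complete}
Assume GRH and LI.
\begin{enumerate}
\item[(a)] If $n=o((\log q)^2/D(q))$, then $\Delta_n(A)\to0$ for every choice of $A$.
\item[(b)] If $n/(\log q)^2\to\infty$ and $A=-A$, then $\Delta_n(A)\to1$.
\item[(c)] Let $q$ be prime, and let $A$ be a uniformly random set of $n$ reduced residues. Then $\Delta_n(A)$ tends in probability to $0$ if $n=o(\sqrt q\log q)$, and to $1$ if $n/(\sqrt q\log q)\to\infty$.
\end{enumerate}
\end{corollary}

For complete rankings we can also describe the transition itself. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{window}
Assume GRH and LI. Suppose that \eqref{range} holds with $k=n$, and that $\rho(A)\to\sigma\sqrt2$ with $0<\sigma<\infty$. If $\ba$ is a uniformly random ordering of $A$, then $n!\,\delta_A(\ba)$ converges in distribution to $\exp(\sigma g-\sigma^2/2)$,  where $g$ is standard normal. Moreover, $\Delta_n(A)\to2\Phi(\sigma/2)-1$.
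\end{theorem}

The main obstacle is that a function of the first $k$ places is very far from smooth, and may involve as many as $\phi(q)$ variables. We replace the contributions of the zeros by normal variables from the top down. After a common term is added to all contestants, the zeros already replaced supply noise that is \emph{independent from one contestant to another}. This noise smooths the test function enough for us to replace the next block of zeros. Its independence gives square-root cancellation, with an effective dimension of order $k$ rather than $n$.

Several ingredients have precedents. Adding a common quantity to the error terms in order to gain independence was used for three-way races by Lin and Martin \cite{LM}. A Lindeberg-type replacement argument appears in \cite{FHL}, and normal comparison inequalities in \cite{HL}; the interpolation behind such inequalities goes back to Plackett \cite{P}. The proof of Theorem~\ref{window} follows a standard pattern in the theory of rank tests \cite{HS}.

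Section~\ref{background} sets up the random model, and Section~\ref{correlations} estimates its correlations. The smoothing estimate is proved in Section~\ref{derivatives} and applied in Section~\ref{comparison}. Section~\ref{statistic} constructs a statistic that detects unfairness. We prove the results above in Section~\ref{proofs}, and comment on their scope in Section~\ref{discussion}.

\section{Background information}\label{background}

We assume that $q$ is large, and write $G=(\mathbb Z/q\mathbb Z)^\times$, $\phi=\phi(q)$, and $\cL=\log q$. For a matrix $M$, we denote by $\|M\|$ its Hilbert--Schmidt norm, by $\|M\|_{\op}$ its operator norm, and by $M_A$ its restriction to $A\times A$. The notation $M\succeq M'$ means that $M-M'$ is positive semidefinite. The letter $Z$ denotes a standard normal vector in $\R^A$.

We use two classical estimates \cite[Chapters 13--14]{MV}. For $T\ge4$, the number of zeros of $L(s,\chi^*)$ with $0<\gamma\le T$ is
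\begin{equation}\label{count}
\frac T{2\pi}\log\frac{q^*T}{2\pi e}+O(\log q^*T).
\end{equation}
On GRH, for nonprincipal $\chi$,
\begin{equation}\label{pnt}
\sum_{l\le x}\Lambda(l)\chi^*(l)\ll\sqrt x(\log qx)^2.
\end{equation}

\begin{definition}\label{X def}
To each character $\chi$ and each positive ordinate $\gamma$ of $L(s,\chi^*)$, attach an independent random variable $U_\gamma$ that is uniform on the unit circle. For $a\in G$, define
\[
X_a=\sum_\chi\sum_{\gamma>0}w_\gamma\Re\big(\overline\chi(a)U_\gamma\big),\qquad
w_\gamma=\frac2{\sqrt{V(\frac14+\gamma^2)}},
\]
and $\beta_a=(1-\#\{b\in G\colon b^2=a\})/\sqrt V$.
\end{definition}

By \cite{RS} (see also \cite[Proposition 2.3]{FiM}), the limiting logarithmic distribution of
\[
\bigg(\frac{\log x}{\sqrt{Vx}}\big(\phi\,\pi(x;q,a)-\pi(x)\big)\bigg)_{a\in A}
\]
is that of $(X_a+\beta_a)_{a\in A}$ with the principal character omitted. That character adds the same quantity to every coordinate, and ties have probability $0$. Hence $\delta_A(\ba)$ is the probability that the $k$ largest coordinates of $(X_a+\beta_a)_{a\in A}$ are indexed, in order, by $\ba$.

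By the functional equation, the covariance matrix $C$ of $X$ has entries $r(ab^{-1})$. Its diagonal entries equal $1$, and its eigenvalues are $\lambda_\chi=\phi v(\chi)/V$. Without the principal character, one of these eigenvalues would vanish.

\section{Correlations between the error terms}\label{correlations}

Parts (a) and (b) of our first lemma are essentially known \cite{FiM,L2}, but they come out of the proof of part (c) at little cost.

\begin{lemma}\label{r lemma}
The following estimates hold.
\begin{enumerate}
\item[(a)] $v(\chi)=\log q^*+O(\log\cL)$ and $V=\phi(\cL+O(\log\cL))$.
\item[(b)] $r(g)\ll1/\cL$ for $g\ne1$, and $r(-1)\sim-(\log2)/\cL$.
\item[(c)] $\sum_{g\ne1}r(g)^2\asymp D(q)/\cL^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For nonprincipal $\chi$, \cite[Lemma 3.5]{FiM} states that
\[
v(\chi)=\log\frac{q^*}\pi-\gamma_0-(1+\chi(-1))\log2+2\Re\frac{L'}L(1,\chi^*),
\]
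where $\gamma_0$ is Euler's constant. By \eqref{pnt} and partial summation,
\begin{equation}\label{v formula}
v(\chi)=\log\frac{q^*}{2\pi}-\gamma_0-\chi(-1)\log2-2\Re P(\chi)+O(1/\cL),
\end{equation}
where $P(\chi)=\sum_{l\le\cL^6}\Lambda(l)\chi^*(l)/l\ll\log\cL$. For the principal character, \eqref{v formula} holds with error $O(\log\cL)$, which is negligible in the averages below.

Choose $\chi$ uniformly at random, and write $q/q^*=\prod_{p\mid q}p^{j_p}$. The $j_p$ are independent, and
\begin{equation}\label{jp}
\Pr(j_p\ge i)=\phi(q/p^i)/\phi(q)\le2p^{-i}\qquad(p^i\mid q).
\end{equation}
Thus $\E\log(q/q^*)\ll\sum_{p\mid q}(\log p)/p\ll\log\cL$, and (a) follows.

We next claim that $\E|P(\chi)|^2\ll1$. For the terms with $(l,q)=1$, this follows from orthogonality. The powers of a prime $p\mid q$ contribute only when $p\nmid q^*$, an event of probability at most $2/p$. Their total $L^2$-norm is therefore $\ll\sum_p p^{-3/2}\log p\ll1$.

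For $g\ne1$, orthogonality also gives
\begin{equation}\label{conductor}
\E\big(\chi(g)\log q^*\big)=-\sum_{\substack{p^i\mid q,\ i\ge1\\g\equiv1\ (\mathrm{mod}\ q/p^i)}}\frac{\phi(q/p^i)}{\phi(q)}\log p.
\end{equation}
At most one prime occurs in this sum, which is thus $O(1)$. Since $r(g)=(\phi/V)\E(v(\chi)\chi(g))$, we obtain $r(g)\ll1/\cL$. When $g=-1$, only terms with $q/p^i\le2$ occur, and \eqref{conductor} is $o(1)$. Furthermore, let $l\le\cL^6$ be a power of $p$, and let $q'$ be the largest divisor of $q$ coprime to $p$. Then $\E(\chi(-1)\chi^*(l))$ equals $\phi(q')/\phi(q)$ if $q'\mid l+1$, and vanishes otherwise. Hence $\E(\chi(-1)P(\chi))=o(1)$, and (b) follows from \eqref{v formula}.

Finally, Parseval's identity gives $\sum_{g\ne1}r(g)^2=(\phi/V)^2\Var v(\chi)$. By \eqref{jp}, we have $\Var j_p\asymp1/p$ for odd $p$ and $\Var j_2\ll1$, so that $1+\Var\log q^*\asymp D(q)$. The standard deviations of $v(\chi)$ and $\log q^*$ differ by $O(1)$. This proves the upper bound in (c), and also the lower bound when $D(q)$ is large. When $D(q)$ is bounded, the term $g=-1$ suffices.
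\end{proof}

Characters of small conductor produce small eigenvalues of $C$, and it is convenient to separate them.

\begin{lemma}\label{split}
We can write $C=I+R+R^\flat$, where $R$ and $R^\flat$ are real symmetric matrices with zero diagonal,
\[
R_{ab}\ll1/\cL,\qquad\|R\|_{\op}\ll\cL^{-1/3},\qquad
\|R_A^\flat\|\ll\sqrt n\,e^{-\sqrt{\cL}/2}.
\]
If $q$ is prime, then also $\|R_A^\flat\|\ll n/q$.
\end{lemma}

\begin{proof}
Call $\chi$ exceptional if $\log(q/q^*)\ge\cL^{2/3}$. By \eqref{jp},
\[
\E\sqrt{q/q^*}\le\prod_{p\mid q}\big(1+O(p^{-1/2})\big)\le\exp\big(O(\sqrt{\cL})\big),
\]
so the proportion of exceptional characters is at most $e^{-\sqrt{\cL}}$. By Lemma~\ref{r lemma}(a), we have $\lambda_\chi\ll1$ always, and $\lambda_\chi-1\ll\cL^{-1/3}$ for nonexceptional $\chi$.

For $a\ne b$, we have $C_{ab}=\phi^{-1}\sum_\chi(\lambda_\chi-1)\chi(ab^{-1})$. Let $R^\flat_{ab}$ be the contribution of the exceptional characters, and $R_{ab}$ that of the others. Then $R^\flat_{ab}\ll e^{-\sqrt{\cL}}$, which bounds $R_{ab}$ by Lemma~\ref{r lemma}(b). Parseval's identity gives $\sum_b(R^\flat_{ab})^2\ll e^{-\sqrt{\cL}}$. Up to subtraction of their mean, the eigenvalues of $R$ are $0$ and the nonexceptional $\lambda_\chi-1$, which bounds $\|R\|_{\op}$. For prime $q$, only the principal character is exceptional.
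\end{proof}

From now on, all vectors are restricted to $A$, and $N$ denotes a centered normal vector with covariance matrix $I+R_A$.

\section{Censored vectors and bounds for derivatives}\label{derivatives}

Contestants far from the lead have no influence on the first $k$ places. The following definition lets us take advantage of this.

\begin{definition}\label{level def}
A \emph{level} is either a real number $t\ge1$ or $t=-\infty$. Given a level, set
\[
u=1-\Phi(t),\qquad m=nu,\qquad\ell=\log(e/u).
\]
A measurable function $f\colon\R^A\to[0,1]$ is \emph{censored} if $f(x)$ depends only on $(\max\{x_a,t\})_{a\in A}$. For random vectors $Y$ and $Y'$, let $d_t(Y,Y')$ be the supremum of $|\E f(Y)-\E f(Y')|$ over censored $f$.
\end{definition}

We consider only levels with $m\ge1$, so that $\ell\ll\cL$. For $t\ge1$ we have $t^2\asymp\ell$ and $e^{-t^2/2}\asymp tu$.

\begin{definition}
Let $M\ge1$. A random vector $Y$ is \emph{$M$-tame} if $t=-\infty$, or if
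\[
\E\exp\Big(t\sum_{a\in S}Y_a\Big)\le M^2e^{|S|t^2/2}\qquad\text{for all }S\subseteq A\text{ with }|S|\le6.
\]
For $\ba\in A^j$, with repetitions now allowed, let $s(\ba)$ be the number of distinct entries. For an array $c=(c_{\ba})_{\ba\in A^j}$, put
\[
c\cdot\partial=\sum_{\ba}c_{\ba}\partial_{a_1}\cdots\partial_{a_j},\qquad
|c|_u^2=\sum_{\ba}|c_{\ba}|^2u^{s(\ba)}.
\]
\end{definition}

Since $m\ge1$, we always have
\begin{equation}\label{crude}
|c|_u\ll_j m^{j/2}\max|c_{\ba}|.
\end{equation}

\begin{lemma}\label{derivative lemma}
Let $0<\theta\le1$, let $f$ be censored, and put $F(x)=\E f(x+\sqrt\theta Z)$. Suppose that $\mu$ is independent of $Z$ and that $\mu+\sqrt\theta Z$ is $M$-tame. Then every array $c$ of order $1\le j\le6$ satisfies
\[
\E\big|(c\cdot\partial)F(\mu)\big|\ll M(\ell/\theta)^{j/2}|c|_u.
\]
\end{lemma}

\begin{proof}
Condition on $\mu$. Let $H_\nu$ be the monic Hermite polynomials for the standard normal distribution. For $1\le\nu\le6$, let $h_{\nu,b}$ be the conditional expectation of $H_\nu(Z_b)$ given $\max\{\mu_b+\sqrt\theta Z_b,t\}$. If $b$ occurs $\nu_b$ times in $\ba$, put $h_{\ba}=\prod_{b\colon\nu_b>0}h_{\nu_b,b}$. Differentiating the normal density, and using that $f$ is censored, gives
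\[
(c\cdot\partial)F(\mu)=\theta^{-j/2}\,\E_Z\Big(f(\mu+\sqrt\theta Z)\sum_{\ba}c_{\ba}h_{\ba}\Big).
\]
The $h_{\nu,b}$ have mean $0$ and are independent for different $b$. Thus $h_{\ba}$ and $h_{\ba'}$ are orthogonal unless $\ba$ and $\ba'$ have the same set of entries. Each set arises from $O(1)$ tuples, and so
\begin{equation}\label{orthogonal}
\big|(c\cdot\partial)F(\mu)\big|^2\ll\theta^{-j}\sum_{\ba}|c_{\ba}|^2\,\E_Zh_{\ba}^2.
\end{equation}
Since $\E_Zh_{\ba}^2\ll1$, this settles the case $t=-\infty$.

Now let $t\ge1$, and put $z=(t-\mu_b)/\sqrt\theta$. We claim that
\[
\E_Zh_{\nu,b}^2\le2\E\big(H_\nu(Z_b)^2\,1_{Z_b>z}\big).
\]
For $z<0$, this holds because conditional expectation is a contraction and $H_\nu^2$ is even. For $z\ge0$, it follows by Cauchy--Schwarz from the identity
\[
\E_Zh_{\nu,b}^2=\E\big(H_\nu(Z_b)^2\,1_{Z_b>z}\big)+\big(\E H_\nu(Z_b)1_{Z_b>z}\big)^2/\Phi(z).
\]
For any $y\ge0$, we have $H_\nu(x)^2e^{-x^2/2}\ll(1+y)^{2\nu}e^{y^2/2-yx}e^{-(x-y)^2/4}$. Integrating over $x>z$ gives a quantity that is $\ll(1+y)^{2\nu-1}e^{y^2/2-yz}$. The choice $y=t\sqrt\theta$ yields
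\[
\E_Zh_{\nu,b}^2\ll t^{2\nu-1}\exp\big(t\mu_b+\tfrac12\theta t^2-t^2\big).
\]
We multiply these bounds over the $s=s(\ba)$ distinct entries and average over $\mu$. Tameness gives
\[
\E h_{\ba}^2\ll M^2t^{2j-s}e^{-st^2/2}\ll M^2\ell^ju^s.
\]
The lemma follows from \eqref{orthogonal}.
\end{proof}

\section{Comparison with normal variables}\label{comparison}

For $T\ge0$, let $X^{(T)}$ be obtained from $X$ by replacing every $U_\gamma$ with $\gamma>T$ by an independent, rotation-invariant complex normal variable $U'_\gamma$ with $\E|U'_\gamma|^2=1$. In particular, $X^{(0)}$ is normal with covariance matrix $C_A$. Our first lemma starts the replacement at infinite height.

\begin{lemma}\label{start}
For fixed $q$, the total variation distance between $X^{(T)}$ and $X$ tends to $0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
It suffices to treat each character separately. Let $\omega_\gamma=w_\gamma/(\sum_{\gamma'>T}w_{\gamma'}^2)^{1/2}$, so that $\max_{\gamma>T}\omega_\gamma\to0$ by \eqref{count}. The characteristic function of $\sum_{\gamma>T}\omega_\gamma U_\gamma$ at $\xi\in\R^2$ is $\prod_{\gamma>T}J_0(\omega_\gamma|\xi|)$, which tends to $e^{-|\xi|^2/4}$.

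The standard bounds $0\le J_0(x)\le e^{-x^2/4}$ for $0\le x\le1$ and $|J_0(x)|\le\sqrt{2/\pi x}$ for $x\ge1$ imply that $|J_0(x)|\le(1+x^2)^{-1/4}$. Once $\max\omega_\gamma\le\frac14$, concavity of the logarithm bounds the product in absolute value by the integrable function $(1+|\xi|^2/16)^{-4}$. The densities therefore converge pointwise, and hence in $L^1$ by Scheff\'e's lemma.
\end{proof}

\begin{proposition}\label{replacement}
For every level with $1\le m\le q^{3/5}$, we have $d_t(X+\beta,X^{(0)})\ll q^{-1/11}$.
\end{proposition}

\begin{proof}
Let $T_0$ be a large absolute constant, and let $T=2^iT_0$ with $i\ge0$. The contribution of the zeros above $T$ to $X^{(T)}$ is normal. As a vector indexed by $G$, it has a covariance matrix with eigenvalues
\[
\frac\phi V\sum_{\substack{|\gamma|>T\\L(1/2+i\gamma,\chi^*)=0}}\frac1{\frac14+\gamma^2}\gg\frac1{T\cL}
\]
by \eqref{count}; here it matters that the principal character is included. This contribution is therefore distributed as $\sqrt\theta Z$ plus an independent normal vector, where $\theta=c_0/(T\cL)$ for an absolute constant $c_0>0$.

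We now replace the block of ordinates $(T/2,T]$, or $(0,T_0]$ if $i=0$. For each character, the block contains $O(T\log qT)$ ordinates, and each satisfies
\begin{equation}\label{weights}
w_\gamma^2/\theta\ll1/(\phi T).
\end{equation}
For $0\le s\le1$, replace each $U_\gamma$ in the block by $U'_\gamma$, independently with probability $s$. Write the resulting vector, including the shift $\beta$, as $\mu+\sqrt\theta Z$. Let $\mu^\gamma$ denote $\mu$ with the term belonging to $\gamma$ deleted.

We check tameness first. We have $\E e^{\Re(zU_\gamma)}\le e^{|z|^2/4}=\E e^{\Re(zU'_\gamma)}$ for $z\in\mathbb C$. Also $t^2r(g)\ll1$ for $g\ne1$ and finite $t$, and $\beta_a\ll_\varepsilon q^{-1/2+\varepsilon}$. Hence $\mu+\sqrt\theta Z$ and $\mu^\gamma+\sqrt\theta Z$ are $O(1)$-tame. Adding a fixed vector with coordinates at most $w_\gamma|z|$ in size multiplies the tameness constant by $e^{O(|z|)}$.

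Let $f$ be censored, and let $F$ be as in Lemma~\ref{derivative lemma}. Then
\[
\frac d{ds}\E F(\mu)=\sum_{\chi,\gamma}\E\Big(F\big(\mu^\gamma+w_\gamma\Re(\overline\chi U'_\gamma)\big)-F\big(\mu^\gamma+w_\gamma\Re(\overline\chi U_\gamma)\big)\Big),
\]
the sum being over the block. Expand to fifth order about $\mu^\gamma$. By rotation invariance, the odd-order terms vanish and the second-order terms cancel. Put $\partial_\chi=\sum_{a\in A}\chi(a)\partial_a$. Since $\E|U'_\gamma|^4=2$, the fourth-order terms leave
\[
\frac{w_\gamma^4}{64}\,\E\,\partial_\chi^2\partial_{\overline\chi}^2F(\mu^\gamma).
\]
To bound the integral remainder, condition on $U_\gamma$ or $U'_\gamma$ and apply Lemma~\ref{derivative lemma} and \eqref{crude} with $j=6$. The result is $O(w_\gamma^6(\ell m/\theta)^3)$. We may also replace $\mu^\gamma$ by $\mu$ in the last display with an error of this size: the reinserted term has mean $0$, and the second-order remainder again involves six derivatives. By \eqref{weights},
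\begin{equation}\label{block derivative}
\frac d{ds}\E F(\mu)=\E(c\cdot\partial)F(\mu)+O\bigg(\frac{\ell^3m^3\log qT}{\phi^2T^2}\bigg),
\end{equation}
where
\[
c_{\ba}=\kappa(a_1a_2a_3^{-1}a_4^{-1}),\qquad
\kappa(g)=\sum_\chi\kappa_\chi\chi(g),\qquad
\kappa_\chi=\frac1{64}\sum_\gamma w_\gamma^4\ll\frac{\theta^2\log qT}{\phi^2T}.
\]

Having replaced all characters simultaneously, we can now use their orthogonality. Put $Q=\theta^2(\log qT)/(\phi T)$. Then $\sum_g|\kappa(g)|^2=\phi\sum_\chi\kappa_\chi^2\ll Q^2$. The tuples with four distinct entries contribute $O(n^3u^4Q^2)$ to $|c|_u^2$, as we see by summing over $a_4$ first. The other tuples contribute $O(m^3Q^2)$. Thus $|c|_u\ll m^{3/2}Q$, and Lemma~\ref{derivative lemma} bounds the main term in \eqref{block derivative} by $O(\ell^2m^{3/2}(\log qT)/(\phi T))$.

We integrate over $s$, sum over the blocks, and apply Lemma~\ref{start}, obtaining
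\[
d_t(X+\beta,X^{(0)}+\beta)\ll\cL^3m^{3/2}/\phi+\cL^4m^3/\phi^2\ll q^{-1/11}.
\]
Finally, differentiate $\E f(X^{(0)}+s\beta)$ with respect to $s$. Lemma~\ref{derivative lemma}, with $j=1$ and $\theta\asymp1/\cL$, shows that removing $\beta$ costs $O(\cL\sqrt m\max|\beta_a|)=O(q^{-1/11})$.
\end{proof}

\begin{proposition}\label{normal comparison}
Suppose that \eqref{range} holds and that $1\le m\le Kk$ for a fixed $K$. Then
\[
d_t(X+\beta,N)=o(1),\qquad d_t(N,Z)\ll\ell u\|R_A\|,\qquad
\ell u\|R_A\|=\ell u\rho(A)+o(1),
\]
where the implied constant is absolute.
\end{proposition}

\begin{proof}
Let $Y_0$ and $Y_1$ be centered normal vectors whose covariance matrices $C_0,C_1\succeq\theta I$ have unit diagonal and off-diagonal entries $O(1/\cL)$. Let $\mu_s$ be centered normal with covariance matrix $(1-s)C_0+sC_1-\theta I$. Then $\mu_s+\sqrt\theta Z$ is $O(1)$-tame, and Gaussian integration by parts gives
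\[
\frac d{ds}\E F(\mu_s)=\tfrac12\E\big((C_1-C_0)\cdot\partial\big)F(\mu_s).
\]
Lemma~\ref{derivative lemma} therefore yields $d_t(Y_0,Y_1)\ll\theta^{-1}\ell u\|C_1-C_0\|$.

For the pair $(N,Z)$, we may take $\theta=\frac12$, which proves the second assertion. For the pair $(X^{(0)},N)$, we may take $\theta\asymp1/\cL$, and the bound is $O(\cL^2u\|R_A^\flat\|)$. This quantity is $o(1)$ by Lemma~\ref{split}: in the first case of \eqref{range} we have $u\sqrt n\le K\cL^3$, and in the second we have $un/q\le Kq^{-3/7}$. In both cases $m\le q^{3/5}$ for large $q$, so the first assertion follows from Proposition~\ref{replacement}. The third follows because $\rho(A)=\|R_A+R_A^\flat\|$.
\end{proof}

\section{A statistic that detects the correlations}\label{statistic}

In this section we assume that $u\le\frac1{10}$, and we abbreviate $R_A$ to $R$.

\begin{definition}
For $B\subseteq A$, define
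\[
S(B)=\sum_{a,b\in A}R_{ab}\big(1_B(a)-u\big)\big(1_B(b)-u\big).
\]
\end{definition}

We show that $S$ is small on the leaders of a uniform ranking, and large on the leaders of $N$.

\begin{lemma}\label{uniform lemma}
Fix $K\ge1$, and suppose that $m\to\infty$. With probability $1-O(K^{-2})$, a uniformly random ordering of $A$ has the property that $|S(B)|\le K^3u\|R\|$ for every initial segment $B$ with $\big||B|-m\big|\le K\sqrt m$.
\end{lemma}

\begin{proof}
Generate the ordering by sorting independent uniform variables $\xi_a\in[0,1]$ in increasing order, and put $B(s)=\{a\colon\xi_a\le s\}$. By Chebyshev's inequality, with probability $1-O(K^{-2})$, every segment in question equals $B(s)$ for some $s$ with $|s-u|\le2K\sqrt{u/n}$. All such $s$ lie in $[0,2u]$.

The processes $M_a(s)=(1_{\xi_a\le s}-s)/(1-s)$ are independent martingales with $\E M_a(s)^2=s/(1-s)$. Since $R$ has zero diagonal, $\langle RM(s),M(s)\rangle$ is also a martingale, with second moment $2\|R\|^2s^2/(1-s)^2$. Writing $\one$ for the all-ones vector, we have
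\[
S(B(s))=(1-s)^2\langle RM,M\rangle+2(1-s)(s-u)\langle R\one,M\rangle+(s-u)^2\langle R\one,\one\rangle.
\]
As $|R\one|\le\sqrt n\|R\|$, Doob's inequality shows that the supremum of $|S(B(s))|$ over our range has $L^2$-norm $O(K^2u\|R\|)$. Another application of Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{normal lemma}
The random set $B=\{a\colon N_a>t\}$ satisfies
\[
\E|B|=m,\qquad\Var|B|\ll m,\qquad\E S(B)\gg\ell u^2\|R\|^2,\qquad\Var S(B)\ll u^2\|R\|^2.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. For $a\ne b$, Plackett's identity \cite{P} reads
\[
\Pr(N_a>t,\,N_b>t)-u^2=\int_0^{R_{ab}}\frac{e^{-t^2/(1+x)}}{2\pi\sqrt{1-x^2}}\,dx.
\]
Since $t^2R_{ab}\ll1$, the integrand is $\asymp e^{-t^2}\asymp\ell u^2$. This proves the third assertion, and shows that $\Pr(N_a>t,\,N_b>t)\ll u^2$.

For the variances, write $N=\mu+\sqrt\theta Z$ with $\theta=0.98$. By Lemma~\ref{split}, the covariance matrix $0.02I+R$ of $\mu$ lies between $0$ and $I$. The Gaussian Poincar\'e inequality therefore gives $\Var h(\mu)\le\E|\nabla h(\mu)|^2$. Applying it to $h$ and to $h^2$ shows that, for smooth bounded $h$ with mean $0$,
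\begin{equation}\label{L4}
\|h(\mu)\|_{L^4}\ll\big\||\nabla h(\mu)|\big\|_{L^4}.
\end{equation}

Let $u_a=1-\Phi((t-\mu_a)/\sqrt\theta)$ be the conditional probability that $a\in B$, and let $u'_a$ be its derivative with respect to $\mu_a$. Both are $\ll\exp(t\mu_a+\frac12\theta t^2-t^2)$, and so
\[
\|u_a\|_{L^4}+\|u'_a\|_{L^4}\ll e^{-0.47t^2}\ll u^{9/10}.
\]
Given $\mu$, the events $a\in B$ are independent. Hence
\[
\Var|B|\le\sum_a\E u_a+\sum_a\E(u'_a)^2\ll m.
\]

Put $y_a=\sum_bR_{ab}(u_b-u)$, which has mean $0$. By \eqref{L4} and Minkowski's inequality, $\|y_a\|_{L^4}^2\ll u^{9/5}\sum_bR_{ab}^2$. Conditional independence gives
\[
\Var(S(B)\mid\mu)\le2\sum_{a,b}R_{ab}^2u_au_b+4\sum_au_ay_a^2.
\]
We have seen that $\E u_au_b\ll u^2$ for $a\ne b$. By Cauchy--Schwarz, the right-hand side thus has mean $\ll(u^2+u^{27/10})\|R\|^2$. Finally, the gradient of $\E(S(B)\mid\mu)$ is $(2u'_ay_a)_{a\in A}$, so its variance is at most $4\sum_a\E(u'_ay_a)^2\ll u^{18/5}\|R\|^2$.
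\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\eta_k(A)\to0$, and fix $K\ge2$. If $Kk/n\le1-\Phi(1)$, choose the level with $u=Kk/n$; otherwise choose $t=-\infty$. In either case, $1\le m\ll Kk$ and $\ell u\rho(A)\ll K\eta_k(A)$. Proposition~\ref{normal comparison} gives $d_t(X+\beta,Z)\to0$.

Let $\mathcal S$ be any set of outcomes. Let $f$ be the indicator of the event that at least $k$ coordinates exceed $t$ and that the first $k$ places form an element of $\mathcal S$. This function is censored. The ranking of $Z$ is uniform, and by Chebyshev's inequality the probability that fewer than $k$ of its coordinates exceed $t$ is $O(1/K)$. Therefore
\[
\frac{(n-k)!}{n!}|\mathcal S|-\sum_{\ba\in\mathcal S}\delta_A(\ba)\le d_t(X+\beta,Z)+O(1/K).
\]
The maximum of the left-hand side over $\mathcal S$ is $\Delta_k(A)$. Since $K$ is arbitrary, $\Delta_k(A)\to0$.

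Now suppose that $\eta_k(A)\to\infty$. Lemma~\ref{r lemma}(c) gives
\begin{equation}\label{rho bound}
\rho(A)\ll\sqrt{nD(q)}/\cL.
\end{equation}
Hence $\eta_k(A)\ll k$, and so $k\to\infty$. Choose the level with $u=k/(10n)$. Then $m=k/10\to\infty$, and Proposition~\ref{normal comparison} shows that $\ell u\|R_A\|\to\infty$. Fix $K\ge1$. By Lemma~\ref{normal lemma}, with probability $1-O(K^{-2})-o(1)$, the set $B$ of coordinates of $N$ exceeding $t$ satisfies
\begin{equation}\label{test}
\big||B|-m\big|\le K\sqrt m\qquad\text{and}\qquad S(B)>K^3u\|R_A\|.
\end{equation}
The indicator of this event is censored, so Proposition~\ref{normal comparison} gives the same conclusion for $X+\beta$.

On this event, $B$ is an initial segment of the ranking of length at most $k$. The outcomes having an initial segment that satisfies \eqref{test} therefore carry density $1-O(K^{-2})-o(1)$. By Lemma~\ref{uniform lemma}, they form a proportion $O(K^{-2})$ of all outcomes. It follows that $\Delta_k(A)\to1$.
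\end{proof}

The corollaries use two monotonicity properties, both valid because forgetting information cannot increase total variation distance. First, $\Delta_k(A)$ is nondecreasing in $k$. Second, $\Delta_n(A)\ge\Delta_{|A'|}(A')$ for $A'\subseteq A$.

\begin{proof}[Proof of Corollary~\ref{full}]
By monotonicity we may assume that $k\le\sqrt\phi\,\cL^3$, so that \eqref{range} holds and $\log(e\phi/k)\asymp\cL$. Lemma~\ref{r lemma}(c) gives $\rho(G)\asymp\sqrt{\phi D(q)}/\cL$. Hence $\eta_k(G)\asymp k\sqrt{D(q)/\phi}$, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{complete}]
Since $\eta_n(A)=\rho(A)$, part (a) follows from \eqref{rho bound}. For part (b), pass to a symmetric subset if necessary, so that $n\le\cL^6$. Then $\rho(A)^2\ge nr(-1)^2\gg n/\cL^2\to\infty$, and Theorem~\ref{main} applies.

For part (c), we have
\[
\E\rho(A)^2=\frac{n(n-1)}{\phi-1}\sum_{g\ne1}r(g)^2\ll\frac{n^2}{q\cL^2},
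\]
so the first assertion follows from Markov's inequality and the second case of \eqref{range}. The number of pairs $\{a,-a\}$ contained in $A$ has mean $n(n-1)/(2\phi-2)$. Its variance is at most its mean, since the indicators of disjoint pairs are negatively correlated. If $n/(\sqrt q\cL)\to\infty$, then $|A\cap(-A)|/\cL^2\to\infty$ in probability, and we apply part (b) to $A\cap(-A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{window}]
Write $R=R_A$. Proposition~\ref{normal comparison}, with $t=-\infty$, shows that $\|R\|^2\to2\sigma^2$ and that $X+\beta$ and $N$ are at total variation distance $o(1)$. Also $\|R\|_{\op}\to0$, which forces $n\to\infty$.

Let $W$ be the density of the law of $N$ with respect to that of $Z$. The eigenvalues $r_i$ of $R$ sum to $0$. If $g_i$ are the coordinates of $Z$ in an orthonormal eigenbasis, then
\begin{equation}\label{likelihood}
\log W(Z)=\frac12\sum_i\bigg(\frac{r_ig_i^2}{1+r_i}-\log(1+r_i)\bigg)
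=\tfrac12\langle RZ,Z\rangle-\tfrac12\sigma^2+o(1)
\end{equation}
in probability. By the central limit theorem, $W(Z)$ converges in distribution to $\exp(\sigma g-\sigma^2/2)$. The limit has mean $1$, so the variables $W(Z)$ are uniformly integrable.

It remains to show that $W(Z)$ is essentially determined by the ranking of $Z$. Let $Z'$ be a conditionally independent copy of $Z$ given that ranking. By the Glivenko--Cantelli theorem, $Z_a-Z'_a\to0$ in probability. Since all their moments are bounded, the exchangeable array $Y_{ab}=Z_aZ_b-Z'_aZ'_b$, for $a\ne b$, satisfies $\E Y_{ab}^2\to0$.

Choose $\alpha\in\R^A$ with $(n-2)\alpha_a+\sum_b\alpha_b=(R\one)_a$ for all $a$. Set $\widetilde R_{ab}=R_{ab}-\alpha_a-\alpha_b$ for $a\ne b$, and $\widetilde R_{aa}=0$. The rows of $\widetilde R$ sum to $0$. Since $|\alpha|\le|R\one|/(n-2)$, we have $\|R-\widetilde R\|\ll\|R\|_{\op}\to0$, so we may replace $R$ by $\widetilde R$ in \eqref{likelihood}. Label the elements of $A$ by $1,\dots,n$. The vanishing row sums give
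\[
\E\Big(\sum_{a\ne b}\widetilde R_{ab}Y_{ab}\Big)^2
=\|\widetilde R\|^2\,\E\big(2Y_{12}^2-4Y_{12}Y_{13}+2Y_{12}Y_{34}\big)\to0.
\]
Thus $W(Z)-W(Z')\to0$ in probability, and therefore in $L^1$. By Jensen's inequality, $W(Z)$ differs by $o(1)$ in $L^1$ from its conditional expectation given the ranking.

At a ranking $\ba$, this conditional expectation equals $n!$ times the probability that $N$ has ranking $\ba$. It therefore differs from $n!\,\delta_A(\ba)$ by $o(1)$ in $L^1$. This proves the first assertion, and also that
\[
\Delta_n(A)\to\tfrac12\E\big|e^{\sigma g-\sigma^2/2}-1\big|=2\Phi(\sigma/2)-1.\qedhere
\]
\end{proof}

\section{Discussion}\label{discussion}

The contrast between $\log q$ and $(\log q)^2$ has a simple interpretation. The largest correlations between contestants have size $1/\log q$. A specially chosen ranking can align about $n$ of them, while a typical ranking sees them with square-root cancellation. For prime $q$, the extreme biases of \cite{FHL} are thus confined to a vanishing proportion of rankings, carrying vanishing total density, throughout the range $n=o((\log q)^2)$.

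In the full race, the logarithmic factor in $\eta_k$ compensates for the weakness of the correlations. Opposite residues, for example, appear together among the leaders less often than chance predicts, by a constant factor. For prime $q$, the threshold $\sqrt q$ is the birthday threshold at which such pairs first occur.

Our results concern almost all outcomes, and they do not enlarge the range in which \emph{every} outcome is known to be fair. For composite $q$, Corollary~\ref{complete} locates the worst-case threshold for complete rankings only up to the factor $D(q)$. Theorem~\ref{main} reduces the removal of that factor to the problem of maximizing $\rho(A)$ over sets of a given size. We have also not determined the limit of $\Delta_k(A)$ inside the critical window when $k<n$.

\end{document}
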